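# The optimal dispersive rate for quasi-periodic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $\ell^1\to\ell^\infty$ bound $C\,2^{\frac13\log^*t}\,t^{-1/3}$ for subcritical quasi-periodic Schrödinger operators with Diophantine frequency, where $\log^*$ is the iterated logarithm. We also construct arbitrarily small analytic potentials that attain this rate. Thus the free estimate $Ct^{-1/3}$, which holds for every periodic potential, can fail for small analytic quasi-periodic ones.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $|x|_{\mathbb T}=\operatorname{dist}(x,2\pi\mathbb Z)$. On $\ell^2(\mathbb Z)$ consider
$$(H_\theta u)_n=u_{n+1}+u_{n-1}+V(\theta+n\alpha)u_n .$$
Here $V:\mathbb T^d\to\mathbb R$ is analytic and $\alpha$ is Diophantine: $|j\cdot\alpha|_{\mathbb T}\ge c|j|^{-\tau}$ for $j\in\mathbb Z^d\setminus\{0\}$. Put
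$$\mathcal D(t)=\|e^{-itH_\theta}\|_{\ell^1\to\ell^\infty}.$$
As a function of $\theta$, this norm is lower semicontinuous and invariant under $\theta\mapsto\theta+\alpha$, so it is constant. We use the same notation for Jacobi matrices.

**Previous results.**

- Sagiv, Kassem and Weinstein [SKW] proved dispersive estimates for periodic Jacobi matrices on the half-line. Damanik, Fillman and Young [DFY] proved $\mathcal D(t)\lesssim t^{-1/3}$ for all periodic operators on the line.
- For sufficiently small analytic quasi-periodic $V$, Bambusi and Zhao [BZ] proved $\mathcal D(t)\lesssim e^{C(\log\log t)^2}t^{-1/3}$.
- For limit-periodic operators in the Pastur–Tkachenko class, Black, Damanik, Fillman and Young [BDFY] proved $\mathcal D(t)\lesssim_\epsilon t^{-1/3+\epsilon}$.
- For general subcritical $V$, Wang and Zhou [WZ] proved $t^{-1/2}$ decay of the diagonal entries of the propagator.

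These results leave open whether a global estimate holds throughout the subcritical regime, and whether the loss in [BZ] can be removed. We answer both questions. Let $\log^*t$ be the number of times the logarithm must be applied to $t$ to reach a number at most $1$.

**Theorem 1.** *The estimate*
$$\mathcal D(t)\le C\,2^{\frac13\log^*t}\,t^{-1/3}\qquad(t\ge1)\tag{1}$$
*holds in each of the following cases.*

*(a) $d=1$, $\alpha$ is Diophantine, and $V$ is subcritical: at each energy in the spectrum, the Lyapunov exponent vanishes for all small imaginary shifts of $\theta$. This includes the almost Mathieu potential $2\lambda\cos\theta$ for every $|\lambda|<1$.*

*(b) $d\ge1$, $\alpha$ is Diophantine, and $V$ is sufficiently small in a given complex strip.*

*(c) The operator is a Pastur–Tkachenko Jacobi matrix $J$. That is, its off-diagonal entries have a positive lower bound, and there are $q_k$-periodic $J_k$ with $q_k\mid q_{k+1}$ and $e^{\eta q_{k+1}}\|J-J_k\|\to0$ for every $\eta$.*

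Write $\|f\|_r=\sum_j|\hat f(j)|e^{r|j|}$.

**Theorem 2.** *For every Diophantine $\alpha\in\mathbb R$ and all $r_0,\epsilon_0>0$, there is a real $V$ with $\|V\|_{r_0}<\epsilon_0$ such that*
$$\limsup_{t\to\infty}\ 2^{-\frac13\log^*t}\,t^{1/3}\,\mathcal D(t)>0 .$$

Taking $V$ to depend on one coordinate gives examples for every $d$. So (1) is optimal in classes (a) and (b). We do not decide whether the loss occurs for the almost Mathieu operator itself.

**Method.** The starting point is the idea of [SKW]: when no Fourier transform is available, use spectral data to write the propagator as an oscillatory integral whose phase is the quasimomentum, and apply van der Corput's lemma band by band. We make this uniform in the number of bands. We use the integral formula for the quasimomentum from [DFY] and, as in [WZ], the product formula for reflectionless Green functions.

The new ingredient concerns inflection points of the dispersion relation that share one velocity. A small gap placed at such a point splits it into two and multiplies the third derivative by $4$. The coefficient of $t^{-1/3}$ then grows by $2\cdot4^{-1/3}=2^{1/3}$. Lemma 6 shows that no arrangement of gaps does better, and that each doubling costs one exponential in scale.

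**The general upper bound.** Let $J$ be a bounded Jacobi matrix with spectrum $\Sigma$ and resolvent entries $G_{nm}(z)$. Then
$$-\frac1{G_{00}(z)}=z-J_{00}+\int\frac{d\nu_+(x)+d\nu_-(x)}{x-z},$$
where $\nu_\pm$ is $J_{0,\pm1}^2$ times the spectral measure of the restriction of $J$ to $\pm\mathbb N$. One calls $J$ *reflectionless* if $\operatorname{Re}G_{00}(x+i0)=0$ and $\nu_+'(x)=\nu_-'(x)$ for a.e. $x\in\Sigma$.

Normalize $\min\Sigma=0$ and $\max\Sigma=1$. The *gaps* are $I_1=(-1,0)$, $I_2=(1,2)$, and the components $I_j=(E_j^-,E_j^+)$, $j\ge3$, of $[0,1]\setminus\Sigma$. Let $\gamma_j=|I_j|$.

**Theorem 3.** *Let $C_0,\tau\ge1$ and $L(\gamma)=C_0\log^\tau(e/\gamma)$. Suppose that $J$ is reflectionless and*
$$\operatorname{dist}(I_j,I_l)\ge 1/L(\min(\gamma_j,\gamma_l))\qquad(j\ne l).\tag{S}$$
*Then (1) holds, with $C$ depending only on $C_0$ and $\tau$.*

## 2. Geometry of the spectrum

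In Sections 2 and 3, constants depend only on $C_0$ and $\tau$. Condition (S) is preserved when gaps are filled in. It implies, for each fixed $p>0$,
$$\#\{j:\gamma_j\ge\gamma\}\lesssim L(\gamma),\qquad \sum_{\gamma_j\le\gamma}\gamma_j^pL(\gamma_j)\lesssim\gamma^pL(\gamma)^2.\tag{2}$$

In this section $\Sigma$ satisfies (S) and has finitely many gaps. Its components are called bands. Put $d_j(x)=\operatorname{dist}(x,I_j)$ and
$$W(x)=\prod_j\Big(1+\frac{\gamma_j}{d_j(x)}\Big)^{1/2}=\exp\frac12\int_{\bigcup I_j}\frac{ds}{|s-x|}.$$
For points $\mu_j\in\overline{I_j}$ let
$$P_\mu(z)=\frac1{\sqrt{z(z-1)}}\prod_{j\ge3}\frac{z-\mu_j}{\sqrt{(z-E_j^-)(z-E_j^+)}}.$$
At real $x\notin\overline{I_j}$, the logarithm of the modulus of the $j$th factor is $\frac12\int_{I_j}\pm|s-x|^{-1}ds$, with the sign changing at $\mu_j$. Hence $|P_\mu|^{\pm1}\le W$ on $\Sigma$.

### Cells

For $\delta=\frac12,\frac14,\dots$, call $I_j$ *$\delta$-large* if $\gamma_j^{3/5}>\delta$. Set $L_\delta=L(\delta^{5/3})$. There are $O(L_\delta)$ such gaps, at mutual distances at least $1/L_\delta$. Define
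$$U_\delta=\{x\in\Sigma:\ d_j(x)>\min(\delta,\gamma_j^{3/5})\text{ for all }j\}.$$
Since $U_1=\emptyset$, the sets $U_\delta\setminus U_{2\delta}$ partition the interior of $\Sigma$.

Subdivide $U_\delta\setminus U_{2\delta}$ according to the nearest endpoint $e$ of a $\delta$-large gap, breaking ties to the left. We call the pieces *cells* of scale $\delta$. A cell lies on one side of its endpoint $e$, at distances in $(\delta,2\delta]$. No $\delta$-large gap lies between two of its points. It meets each band in at most two intervals.

For a given cell, let $I$ be the gap at $e$, let $\gamma=|I|$, and put
$$w=(1+\gamma/\delta)^{1/2}\lesssim\delta^{-1/2}.$$

**Lemma 4.** *On each cell, $W\lesssim L_\delta w$. Moreover, $\int_\Sigma W^{3/2}\lesssim1$. Both statements remain true if (S) is assumed only with $L(\gamma)=C_0\gamma^{-1/100}$.*

*Proof.* The gap $I$ contributes at most $w$ to the product. The other $\delta$-large gaps are at distance at least $1/(2L_\delta)$, so by the integral formula for $W$ they contribute $O(L_\delta)$. For the remaining gaps, $\gamma_j/d_j\le\gamma_j^{2/5}$, and these numbers have bounded sum. Summing over cells gives $\int W^{3/2}\lesssim\sum_\delta L_\delta^{5/2}\delta^{1/4}\lesssim1$. ∎

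### The quasimomentum

Let $g$ be the Green function of $\widehat{\mathbb C}\setminus\Sigma$ with pole at infinity, and let $\omega_z$ be harmonic measure from $z$. The quasimomentum is the analytic function $k$ on $\mathbb C_+$ with $\operatorname{Im}k=g$ and $k(x)=\pi\omega_\infty((-\infty,x])$ on $\Sigma$.

We use two classical formulas [Si, Ch. 5], [DFY, §2]. First, $|k'|=|P_\mu|$, where the $\mu_j$ are the critical points of $g$. Second, the Herglotz representation of $k$ gives, in the interior of $\Sigma$,
$$F(x):=k'(x)=\int_{\mathbb R}\frac{d\sigma(s)}{(s-x)^2},\qquad d\sigma=\frac1\pi g(s)\,ds.\tag{3}$$
In particular, $F\le W$, and $F$ is convex on each band.

**Lemma 5.** *For $j\ge3$, $\mu\in I_j$ and $0<s\le1$,*
$$\prod_{l\ne j}\Big(1+\frac{\gamma_l}{d_l(\mu)}\Big)^{1/2}\lesssim L(\gamma_j),\qquad g(\mu)\lesssim\gamma_jL(\gamma_j),\tag{4}$$
$$\omega_\mu\{|x-\mu|\ge s\}\lesssim\gamma_jL(\gamma_j)/s.\tag{5}$$
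*For every cell,*
$$\Lambda:=\int_I\frac{d\sigma(s)}{(|s-e|+2\delta)^4}\gtrsim w^4\delta^{-1/2}.\tag{6}$$

*Proof.* Gaps longer than $I_j$ are at distance at least $1/L(\gamma_j)$ from $\mu$, so they contribute $O(L(\gamma_j))$ to the product. The others satisfy $\gamma_l/d_l\le\gamma_lL(\gamma_l)$, which is summable. Integrating $|g'|=|k'|$ across $I_j$ completes the proof of (4).

On $|z|=3$ we have $g\gtrsim1$, by comparison with the Green function of the complement of $[0,1]$. The maximum principle gives, for $|z|\le3$,
$$g(z)\gtrsim|\operatorname{Im}z|,\qquad g(z)\gtrsim\Big|\operatorname{Im}\sqrt{(z-E_j^-)(z-E_j^+)}\Big|.$$
In the square of half-side $s$ centred at $\mu$, with $\Sigma$ removed, the maximum principle now gives
$$\omega_z\{|x-\mu|\ge s\}\le s^{-2}\operatorname{Re}\big((z-\mu)^2\big)+Cg(z)/s.$$
Taking $z=\mu$ proves (5).

Finally, $g(s)\gtrsim(\gamma|s-e|)^{1/2}$ on the half of $I$ adjacent to $e$. For $I_1$ and $I_2$ this follows from the comparison with $[0,1]$. Thus $\Lambda\gtrsim\gamma^{1/2}\min(\gamma,\delta)^{3/2}\delta^{-4}$. Since $\delta^{5/3}<\gamma\le1$, this implies (6). ∎

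### Inflection points with a common velocity

**Lemma 6.** *Let $t$ be large, $\epsilon=t^{-1/10}$ and $\varrho=1/L(t^{-20})$. Let $X$ be a $\varrho$-separated subset of a cell. Suppose that $|F'|\le\epsilon$ and $|F-v|\le\epsilon$ on $X$, for some constant $v$. Then*
$$\text{(i)}\ \ \sum_{x\in X}F''(x)^{-1/2}\lesssim\Lambda^{-1/2},\qquad\qquad\text{(ii)}\ \ \#X\lesssim2^{\log^*t}.$$
*Consequently, by Hölder's inequality,*
$$\sum_{x\in X}F''(x)^{-1/3}\lesssim2^{\frac13\log^*t}\Lambda^{-1/3}.\tag{7}$$

*Proof.* (i) Let $S$ be the sum in (i), and put $p_x=F''(x)^{-1/2}/S$, so that $\sum p_x=1$. Define $h(s)=\sum_xp_x/(s-x)$. Then
$$h(s)^3=\sum_x\left(\frac{p_x^3}{(s-x)^3}+\frac{b_x}{(s-x)^2}+\frac{c_x}{s-x}\right).$$
Separation gives $|b_x|+|c_x|\lesssim p_x\varrho^{-2}$. Also $\sum c_x=0$, because $h^3=O(s^{-3})$ at infinity. Differentiate this identity, integrate against $\sigma$, and use (3):
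$$\int-h^2h'\,d\sigma=\sum_x\left(\frac{p_x^3F''(x)}6+\frac{b_xF'(x)}3+\frac{c_x(F(x)-v)}3\right)=\frac1{6S^2}+O(\epsilon\varrho^{-2}).$$

The integrand is nonnegative. All points of $X$ lie on one side of $I$, so on $I$ the integrand is at least $(|s-e|+2\delta)^{-4}$. The integral is therefore at least $\Lambda$. Since $\Lambda\gtrsim1$ and $\epsilon\varrho^{-2}\to0$, (i) follows.

(ii) Let $x<x'$ be in $X$. By (3),
$$F'(x')-F'(x)=2\int\big((s-x')^{-3}-(s-x)^{-3}\big)\,d\sigma(s).$$
The integrand is positive outside $[x,x']$, and $I_1$ alone contributes at least $c(x'-x)$.

A gap $I_j\subset(x,x')$ is not $\delta$-large, so its distance from both points exceeds $\gamma_j^{3/5}$. By (4), its contribution is $O(\gamma_j^{2-9/5}L(\gamma_j))$. Hence, by (2),
$$x'-x\lesssim\epsilon+\max_{I_j\subset(x,x')}\gamma_j^{1/10}.$$
As $x'-x\ge\varrho\gg\epsilon$, there is a gap of length at least $c(x'-x)^{10}$ between $x$ and $x'$.

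Three points of $X$ at mutual distances at least $s$ therefore enclose two gaps of length at least $cs^{10}$. By (S), they cannot lie in an interval of length $c'/L(s)$.

Let $\mathcal N(s)$ be the least number of intervals of length $s$ that cover $X$. We have shown that $\mathcal N(s)\le2\mathcal N(c'/L(s))$. For all $y$ above a constant, this gives
$$\mathcal N(y^{-2\tau})\le2\,\mathcal N\big((\log y)^{-2\tau}\big).$$
Iterate, starting from $\#X=\mathcal N(t^{-2\tau})$. ∎

## 3. Proof of Theorem 3

### Step 1. Reduction to finitely many gaps

The exponential Herglotz representation and reflectionlessness give $G_{00}=-P_\mu$ for some $\mu$.

Keep only the first $R$ gaps and the corresponding factors of $P_\mu$. Let $\nu^R$ be the measure that then replaces $\nu_++\nu_-$. By Lemma 4, its density is bounded in $L^{3/2}$, uniformly in $R$. Its singular part consists of atoms at those $\mu_j$ that lie in $I_j$. By (4), their masses are $O(\gamma_jL(\gamma_j))$.

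The products converge locally uniformly off $\Sigma$. Hence $\nu^R\to\nu_++\nu_-$ weakly, and each atom converges. By the uniform bounds, the rest of $\nu_++\nu_-$ is absolutely continuous. Each atom belongs to only one of $\nu_\pm$, since otherwise $J$ would have an eigenvalue in a gap.

Split the density of $\nu^R$ equally between the two half-lines, and assign each atom to the same side as in $J$. This defines a reflectionless matrix $J^R$ with exactly the retained gaps [T, Ch. 8]. Its half-line measures converge weakly to $\nu_\pm$, and $J^R_{00}\to J_{00}$. So $J^R\to J$ strongly.

It therefore suffices to prove the theorem when there are finitely many gaps.

### Step 2. The oscillatory integral

We use these standard facts about reflectionless finite-gap matrices [T, Chs. 8–9].

- The spectrum is purely absolutely continuous, and $G_{nn}=-P_{\mu(n)}$ for every $n$.
- The Weyl solutions $\psi_\pm$, normalized at the origin, are the two branches of a meromorphic function on the associated hyperelliptic surface.
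- Inside the bands, $\psi_+$ and $\psi_-$ are nonzero and complex conjugate.

Fix $n\le m$ and let $N=m-n$. Then
$$\langle\delta_n,e^{-itJ}\delta_m\rangle=\frac1\pi\int_\Sigma e^{-itx}\operatorname{Im}G_{nm}(x+i0)\,dx.\tag{8}$$
The function
$$\frac{G_{nm}^2}{G_{nn}G_{mm}}=\frac{\psi_+(m)\psi_-(n)}{\psi_-(m)\psi_+(n)}$$
is unimodular on $\Sigma$ and vanishes to order $2N$ at infinity. Its other zeros and poles arise as follows: each point $\mu_j(n)$ or $\mu_j(m)$ in an open gap contributes a simple zero or a simple pole. The logarithm of its modulus is therefore $-2Ng+\sum_\mu\pm g(\cdot,\mu)$, where $g(\cdot,\mu)$ is the Green function with pole $\mu$.

Taking harmonic conjugates in $\mathbb C_+$, we find on $\Sigma$, up to a unimodular constant,
$$G_{nm}(x+i0)=e^{iNk(x)}A(x),\qquad A(x)=\frac1{\sqrt{x(1-x)}}\prod_{j\ge3}A_j(x),$$
where
$$\log A_j(x)=\frac12\log\left|\frac{(x-\mu_j(n))(x-\mu_j(m))}{(x-E_j^-)(x-E_j^+)}\right|+\frac{i\pi}2\sum_\mu\pm\big(\omega_\mu((-\infty,x])-\mathbf 1_{x>\mu}\big).$$
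The last sum runs over those of $\mu_j(n),\mu_j(m)$ that lie in $I_j$. This formula defines $A_j$ on all of $\mathbb R\setminus\overline{I_j}$.

We have $|A|\le W$. On any subinterval of $[0,1]$ at distance at least $s$ from $I_j$, (5) gives
$$\sup|\log A_j|+\operatorname{Var}(\log A_j)\lesssim\min\{\gamma_jL(\gamma_j)/s,\ \log(e/s)\}.\tag{9}$$

### Step 3. Removing very small gaps

We may assume that $t$ is large. We may also assume $N\le10t$, since otherwise the power series of $e^{-itJ}$ shows that (8) is $O(e^{-t})$.

Let $\Sigma_t$ be obtained by filling in all gaps shorter than $t^{-20}$. Let $k_t$ and $W_t$ be the functions $k$ and $W$ of $\Sigma_t$. Let $A_t$ be $A$ with the factors of the filled gaps deleted, so that $|A_t|\le W_t$.

Let $B$ be the union of the sets $\{d_j\le\gamma_j^{3/5}\}$ over the filled gaps. By (2), $|B|\lesssim t^{-10}$. Lemma 4 then gives
$$\int_{B\cap\Sigma}W+\int_{B\cap\Sigma_t}W_t\lesssim t^{-3}.$$
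Outside $B$, (9) and (2) give $A/A_t=1+O(t^{-3})$.

On $\Sigma$, the equilibrium measure $\omega_\infty$ of $\Sigma$ dominates that of $\Sigma_t$. Both have total mass one, so on $\Sigma$
$$|k-k_t|\le\int_{\Sigma_t\setminus\Sigma}W_t\lesssim t^{-3}.$$

Replacing $(\Sigma,k,A)$ by $(\Sigma_t,k_t,A_t)$ thus changes (8) by $O(t^{-2})$. We make this replacement and drop the subscript. All objects from Section 2 now refer to $\Sigma_t$. It has $O(1/\varrho)$ bands, each of length at least $\varrho=1/L(t^{-20})$.

### Step 4. Summing over cells

We must bound $\int_\Sigma e^{i(Nk-tx)}A\,dx$, and the same integral with $(-N,\bar A)$ in place of $(N,A)$. So let $N$ have either sign. By Lemma 4, (9) and (2), on each interval of a cell,
$$\sup|A|+\operatorname{Var}A\lesssim L_\delta^3w.$$

Van der Corput's lemma states that $|\int e^{i\Phi}A|\lesssim\lambda^{-1/s}(\sup|A|+\operatorname{Var}A)$ on an interval where $|\Phi^{(s)}|\ge\lambda$. For $s=1$ it also requires $\Phi'$ to be monotone. Since $F$ is convex, we can arrange this by cutting each interval in two.

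*Case 1: $NF\le t/2$ throughout the cell.* The trivial bound and the case $s=1$ show that the cell contributes at most a constant times
$$L_\delta^3w\min\{\delta,(\varrho t)^{-1}\}\le L_\delta^3w\,\delta^{5/8}(\varrho t)^{-3/8}\lesssim L_\delta^3\delta^{1/8}t^{-1/3}.$$

In the remaining cases, $N\gtrsim t/(L_\delta w)$ by Lemma 4. By (6),
$$L_\delta^3w\,(N\Lambda)^{-1/3}\lesssim L_\delta^4\delta^{1/6}t^{-1/3}.\tag{10}$$

*Case 2: $\delta\le t^{-1/10}$.* We have $F''\ge6\Lambda$ on the cell, and there are $O(L_\delta)$ bands. Using $s=3$ and (10), the cell contributes $O(L_\delta^5\delta^{1/6}t^{-1/3})$.

*Case 3: $\delta>t^{-1/10}$.* Let $\epsilon=t^{-1/10}$. Let $Z$ be the part of the cell where $|F-t/N|\le\epsilon$ and $|F'|\le\epsilon$. In each band, $Z$ and its complement in the cell consist of boundedly many intervals.

On an interval of the complement, use $s=1$ or $s=2$. Since $w\lesssim t^{1/20}$, we obtain the bound
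$$L_\delta^3w(N\epsilon)^{-1/2}\lesssim L_\delta^4t^{-3/8}.$$
There are only $(\log t)^{O(1)}$ such intervals in all cells together, so their total is $O(t^{-1/3})$.

In each band that meets $Z$, choose a point of $Z$ where $F''$ is at most twice its infimum over that part of $Z$. The points in even-numbered bands are $\varrho$-separated, and so are those in odd-numbered bands. Using $s=3$, (7) and (10), the set $Z$ contributes
$$O\big(L_\delta^4\delta^{1/6}\,2^{\frac13\log^*t}\,t^{-1/3}\big).$$

There are $O(L_\delta)$ cells of scale $\delta$, and $\sum_\delta L_\delta^6\delta^{1/8}<\infty$. This proves Theorem 3. ∎

## 4. Proof of Theorem 1

In cases (a) and (b), the following facts are known.

1. On each bounded gap, the integrated density of states (IDS) equals $j\cdot\alpha/2\pi$ modulo $1$ for some $j\ne0$ [DF]. That gap has length at most $Ce^{-c|j|}$ [LYZZ].
2. The IDS is Hölder continuous. In case (a) this follows from [AJ] and the almost reducibility theorem [A]. For case (b), see [HA].
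3. The Lyapunov exponent vanishes on the spectrum. This holds by definition in case (a), and by [E, HA] in case (b). By Kotani's theorem, $H_\theta$ is then reflectionless for a.e. $\theta$ [DF].

Two gaps of length at least $\gamma$ have labels of size $O(\log(e/\gamma))$. By the Diophantine condition, their IDS values differ by at least $c\log^{-\tau}(e/\gamma)$. This includes the outer gaps, where the IDS is $0$ and $1$. Hölder continuity now gives (S), with a larger exponent. Theorem 3 applies for a.e. $\theta$, and $\mathcal D(t)$ does not depend on $\theta$.

In case (c), periodic matrices are reflectionless, so it suffices to verify (S) for $J_K$ uniformly in $K$. Take two gaps of $J_K$, the shorter of length $\gamma$. Let $k\le K$ be minimal such that both IDS values lie in $q_k^{-1}\mathbb Z$.

If $k>1$, one of the two gaps is closed for $J_{k-1}$. Floquet eigenvalues are Lipschitz in the operator norm. Hence, in all cases, $\gamma\le C_\eta e^{-\eta q_k}$ for every $\eta$.

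The bands of $J_k$ have length at least $e^{-Cq_k}$, because its discriminant has derivative at most $e^{Cq_k}$ on the spectrum. After discarding finitely many terms of the sequence at the outset, we conclude that the two gaps are at distance at least
$$e^{-Cq_k}-2\|J_K-J_k\|\ge\tfrac12e^{-Cq_k}\gtrsim\gamma^{1/100}.$$
By Lemma 4, the density of states $F/\pi$ of $J_K$ is uniformly bounded in $L^{3/2}$. The IDS is therefore uniformly $\frac13$-Hölder. So the distance is in fact at least $cq_k^{-3}\gtrsim\log^{-3}(e/\gamma)$, which is (S). ∎

## 5. Doubling the inflection points

The notation from here on is independent of Sections 2–4. Fix a Diophantine $\alpha\in\mathbb R$ and $r_0>0$. Parameter vectors carry the maximum norm. Let
$$S(x)=\begin{pmatrix}x&-1\\1&0\end{pmatrix},\qquad D(k)=\begin{pmatrix}e^{ik}&0\\0&e^{-ik}\end{pmatrix},\qquad B_*=\begin{pmatrix}-i&i\\1&1\end{pmatrix},$$
and $\sigma_3=\operatorname{diag}(1,-1)$.

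We construct families of potentials with $2^n$ inflection points whose positions $k_m$ and velocities $v_m$ can be prescribed independently.

**Definition.** Let $M=2^n$ and $4^n\le\log(1/\rho)$, and fix an exponent $A$. A *configuration* of generation $n$, radius $\rho$ and width $r$ consists of real centres $k_1^0,\dots,k_M^0$ and functions
$$V_p(\theta),\quad c(p),\quad\mathcal E_m(k,p),\quad B_m(k,p,\theta)\in B_*SL(2,\mathbb C),\quad f_m(k,p,\theta)\in sl(2,\mathbb C).$$
They are holomorphic in $p=(k_m,v_m)_{m\le M}$ and $k$ on the domain
$$|k_m-k_m^0|<\rho,\qquad|v_m-2|<\rho,\qquad|k-k_m^0|<4\rho.$$
For real arguments, the scalar functions are real, $B_m\in B_*SU(1,1)$, and $f_m\in su(1,1)$. We require
$$B_m(\theta+\alpha)^{-1}S\big(c\,\mathcal E_m-V_p(\theta)\big)B_m(\theta)=D(k)e^{f_m(\theta)},\qquad\|f_m\|_r\le\rho^A,\tag{11}$$
$$\partial_k\mathcal E_m(k_m,p)=v_m,\qquad\partial_k^2\mathcal E_m(k_m,p)=0.\tag{12}$$
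Put $\lambda_m(p)=-\frac16\partial_k^3\mathcal E_m(k_m,p)$. The *defect* is the supremum of
$$\|V_p\|_r,\quad|c-1|,\quad|\mathcal E_m|,\quad\|B_m-B_*\|_r,\quad|4^{-n}\lambda_m-\tfrac13|.$$

**Lemma 7.** *For any $A$ and $r$, there are configurations of generation $0$ with arbitrarily small radius and defect.*

*Proof.* Take $V=2\eta(\cos a\theta+\cos2a\theta)$, with $a\in\mathbb N$ to be chosen. On $L^2(\mathbb T)$ consider
$$(\widehat H_ku)(\theta)=e^{ik}u(\theta+\alpha)+e^{-ik}u(\theta-\alpha)+V(\theta)u(\theta).\tag{13}$$
Write $k=-\pi/2+y$ and $\Delta_j=2\sin y-2\sin(y+ja\alpha)$. For $j\ne0$ we have $\Delta_j(0)\ne0$.

The Rayleigh–Schrödinger series starting from $u=1$ is therefore defined to any finite order for small $y$. Truncation gives $u$ and $E$ with $\|(\widehat H_k-E)u\|_r=O(|\eta|^{4A+1})$ and
$$E=2\sin y+\eta^2E_2+\eta^3E_3+O(\eta^4),$$
where
$$E_2=\sum_{j=\pm1,\pm2}\frac1{\Delta_j},\qquad E_3=\frac2{\Delta_1\Delta_2}+\frac2{\Delta_{-1}\Delta_{-2}}+\frac2{\Delta_1\Delta_{-1}}.$$

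The function $E_2$ is odd in $y$. If $a\alpha\equiv\pi/2+\vartheta$ with $\vartheta$ small, then $E_3''(0)=-\vartheta^{-3}+O(\vartheta^{-2})$. Fix $a$ with $E_3''(0)\ne0$. The inflection point of $E$ is at
$$y=\tfrac12E_3''(0)\eta^3+O(\eta^4).$$
Near a small $\eta_0>0$, we can thus use its position $k_1$ as a parameter in place of $\eta$, on a disc of radius $\rho=\eta_0^4$. Put $c=\partial_kE(k_1)/v_1$ and $\mathcal E_1=E/c$.

Let $B_1$ have first column $(e^{ik}u(\theta),u(\theta-\alpha))^T$. As its second column, take the complex conjugate, continued holomorphically from real parameters. The determinant is invariant under $\theta\mapsto\theta+\alpha$ up to $O(|\eta|^{4A+1})$. Multiplying $B_1$ by a scalar function to make the determinant $-2i$ gives (11). The defect is $O(\eta_0)$. ∎

**Proposition 8.** *There are constants $A,C_1\ge50$ and $\rho_*>0$ with the following property. Suppose a configuration of generation $n$ has radius $\rho\le\rho_*$, width $r\in[r_0,r_0+1]$ and defect at most $10^{-3}$.*

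*Then there is a configuration of generation $n+1$, radius $\exp(-4\rho^{-C_1})$ and width $r-2\rho$, whose defect is larger by at most $\rho$.*

*All its potentials are within $\rho^{50}$, in $\|\cdot\|_{r-2\rho}$, of one old potential $V_{\hat p}$. Here $\hat p=(\hat k_m,2)_m$ is real, $|\hat k_m-k_m^0|<\rho/2$, and the $\hat k_m$ are $\rho^2/4$-separated modulo $2\pi$.*

*Proof.* Exponents denoted by $C$ or $C'$ are independent of $A$, $n$ and $\rho$. We choose $A$ in Step 3 and $\rho_*$ last. All fixed points below are locally unique, so they inherit the reality conditions.

**Step 1. Choice of frequencies.** Let $j_0=\log^2(1/\rho)$. Choose real $k_m^*$ within $\rho/4$ of $k_m^0$ such that
$$|2k_m^*\pm2k_l^*-j\alpha|_{\mathbb T}\ge\rho^2\qquad(|j|\le j_0)$$
for all combinations except $2k_m^*-2k_m^*$. These conditions exclude only a proportion $O(M^2j_0\rho)$ of the choices.

Since $\alpha$ is Diophantine, any $\delta^{-C}$ consecutive multiples of $\alpha$ are $\delta$-dense, for small $\delta$. Put $\delta=\rho^{100}$. Let $Q=\rho^{-C_1/5}$, with $C_1$ a sufficiently large constant. We can then choose integers $q_m,q_m'\in[Q,(1+\rho^2)Q]$ and real numbers $\hat k_m,\delta_m$ such that, modulo $2\pi$,
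$$q_m\alpha\equiv2\hat k_m,\qquad q_m'\alpha\equiv2\hat k_m+2\delta_m,$$
with $|\hat k_m-k_m^*|\le\delta$ and $\delta\le\delta_m\le2\delta$. The choice of $k^*$ and the Diophantine condition imply:

- **(F1)** The $2M$ integers $q_m,q_m'$ differ pairwise by more than $j_0$.
- **(F2)** If $j$ is within $j_0$ of some $\pm q_l'$ and $j\ne q_m'$, then $|j\alpha-2\hat k_m|_{\mathbb T}\ge\rho^2/2$.

We add to $V_p$ the potential
$$U=\sum_m\big(h_{m,1}\cos q_m\theta+h_{m,2}\sin q_m\theta+2\eta_m\cos q_m'\theta\big).$$
The parameters $h$ open the gaps that split the inflection points. The parameters $\eta$ supply the extra freedom needed to control the new points independently.

The right side of (11) becomes $D(k)e^\phi$, where
$$e^\phi=e^{f_m}e^{UZ},\qquad Z=B_m^{-1}\begin{pmatrix}0&0\\1&0\end{pmatrix}B_m.$$
In $\|\cdot\|_r$, the matrix $Z$ is within $10^{-2}$ of $\frac12\left(\begin{smallmatrix}-i&i\\-i&i\end{smallmatrix}\right)$.

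**Step 2. A normal form.** We remove nonresonant modes as in [HY], and treat the resonance by a rotation as in [E]. Fix $m$, and put $K=Q^6$ and $\omega=K^{-2\tau}$. The operator
$$\mathcal LY=D(k)^{-1}Y(\cdot+\alpha)D(k)-Y$$
multiplies the $j$th Fourier coefficient by $e^{ij\alpha}-1$ on the diagonal, and by $e^{i(j\alpha\mp2k)}-1$ in the $(1,2)$ and $(2,1)$ entries.

Call the following modes *resonant*: $j=0$ on the diagonal, $j=q_m$ in the $(1,2)$ entry, and $j=-q_m$ in the $(2,1)$ entry. Let $\Pi$ project onto the nonresonant modes with $|j|\le K$. For $|k-\hat k_m|\le\omega$, we have $\|\mathcal L^{-1}\Pi\|\le1/\omega$ in every norm $\|\cdot\|_s$.

For $Y$ in the range of $\Pi$, put
$$g=\log\big(e^{-Y-\mathcal LY}e^\phi e^Y\big)=\phi-\mathcal LY+O\big((\|\phi\|_s+\|Y\|_s)^2\big).$$
If $\|\phi\|_s\le\omega^3$, the map $Y\mapsto Y+\mathcal L^{-1}\Pi g$ is a contraction on a ball of radius $O(\|\phi\|_s/\omega)$. Its fixed point is holomorphic in the data and independent of $s$. It satisfies
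$$e^{-Y(\theta+\alpha)}D(k)e^{\phi(\theta)}e^{Y(\theta)}=D(k)e^{g(\theta)},\qquad\Pi g=0,\qquad\|g\|_s\lesssim\|\phi\|_s.$$

Let $g^0$ be the resonant part of $g$. Define $\xi$ and $\zeta=(\zeta_1,\zeta_2)$ by
$$X(k)=\log\big(D(k-\hat k_m)e^{g^0(0)}\big)=\begin{pmatrix}i\xi&\zeta_1+i\zeta_2\\\zeta_1-i\zeta_2&-i\xi\end{pmatrix}.$$

First take $s=0$ and $|p-\hat p|,|h|,|\eta|<\omega^{10}$. For large $A$ we have $\|\phi\|_0\le\omega^9$, so $X=i(k-\hat k_m)\sigma_3+O(\omega^9)$. Let $z_m\in\mathbb C^2$ be the value of $\zeta$ at the unique zero of $\xi$.

On $|k-\hat k_m|<\omega/2$, the function $\det X=\xi^2-\zeta_1^2-\zeta_2^2$ has one critical point, and there $\xi=O(\omega^8|z_m|)$. Let $-\mu_m$ be the critical value. Taking a square root gives a holomorphic coordinate $y$ with
$$\det X=y^2-\mu_m,\qquad y=k-\hat k_m+O(\omega^9),\qquad\mu_m=z_{m,1}^2+z_{m,2}^2+O(\omega|z_m|^2).\tag{14}$$

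Expand the energy in this coordinate:
$$\mathcal E_m=e_0+e_1y+e_2y^2-\lambda y^3+e_4y^4+O(\omega^{-5}|y|^5).\tag{15}$$
Cauchy estimates give $e_1=2+O(\omega)$, $\lambda=\lambda_m(\hat p)+O(\omega)$ and $e_4=O(\rho^{-4})$. Set
$$a_m=\Big(\frac{e_1-2}\lambda,\frac{e_2}\lambda\Big),\qquad\chi_m=\frac{e_4}\lambda.$$
Doing this for every $m$ defines a holomorphic map in $5M$ variables,
$$\Psi(p,h,\eta)=(a,z,\chi),\qquad|\Psi|\lesssim\rho^{-4}.$$

**Step 3. Inverting $\Psi$.** Consider the *model* obtained by replacing $f_m$ by $0$ and truncating $Z$ to the modes $|j|\le j_0$. This changes $\phi$ by $O(\rho^A)$ in $\|\cdot\|_0$. It therefore changes $\Psi$ and its derivative by $O(\rho^{A-C})$ on a smaller polydisc. We compute the model at $(\hat p,0,0)$.

*First order.* By (12), variations of $p$ give $da_m=(dv_m/\lambda,\,3\,dk_m)$ and $dz=0$. Cauchy estimates give $\partial_p\chi=O(\rho^{-8})$.

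By (F1), the resonant part of $UZ$ is off-diagonal. It involves only $h_m$ and the means of $Z_{12}$ and $Z_{21}$. Hence $\partial_hz$ is block diagonal with bounded inverse, $\partial_h(a,\chi)=0$, and $\partial_\eta\Psi=0$.

*Second order in $\eta$.* Here $\phi=UZ$ lies in the range of $\Pi$. By the Baker–Campbell–Hausdorff formula, the quadratic term of $g^0$ is the resonant part of $\frac12[\phi,\mathcal L^{-1}\phi]$.

All frequencies of this commutator are within $Q/2$ of $0$ or $\pm2Q$. So its resonant part is diagonal, and $z$ has no quadratic term. Computing the diagonal entry shows that $y$ changes by
$$\Xi(k)=\frac12\sum_j\hat\phi_{12}(j)\hat\phi_{21}(-j)\cot\Big(\frac{j\alpha}2-k\Big).$$

By (F2), only the term $j=q_m'$ has a pole in $|k-\hat k_m|<\rho^2/8$. By (F1), the product of Fourier coefficients in that term is $\eta_m^2\hat Z_{12}(0)\hat Z_{21}(0)$. As a function of $y$, the energy thus changes by
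$$-(\Xi\,\partial_k\mathcal E_m)(\hat k_m+y)=-\frac{c_m\eta_m^2}{\delta_m-y}+R(y).$$
Here $|c_m|\asymp1$, and $R$ is holomorphic and $O(\rho^{-4}|\eta|^2)$ on $|y|<\rho^2/8$.

Taking Taylor coefficients, the quadratic term of $a$ is $O(\delta^{-3}|\eta|^2)$. That of $\chi_m$ is
$$-\frac{c_m\eta_m^2}{\lambda\delta_m^5}+O(\rho^{-4}\delta^{-4}|\eta|^2).$$

*The true map.* By the first-order computation and the implicit function theorem, the equations $a=z=0$ determine $(p,h)$ as a holomorphic function of $\eta$, for $|\eta|\le\rho^C$. We work in a polydisc on which $D\Psi$ is within $\rho^2$ of the model derivative just computed.

In the model, this adjustment of $(p,h)$ changes the quadratic term of $\chi$ by $O(\rho^{-9}\delta^{-3}|\eta|^2)$. Hence, along $a=z=0$, the true map satisfies
$$\chi_m(\eta)=\chi_m(0)-\frac{c_m}{\lambda_m(\hat p)\delta_m^5}\big(\eta_m^2+O(\rho|\eta|^2)\big)+O\big(\rho^{-C}|\eta|^3+\rho^{A-C}\big).$$

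Let $\Delta(s)$ be the Jacobian determinant of $\eta\mapsto\chi(\eta)$ at $\eta=(s,\dots,s)$. Choose $C'$ large, and then fix $A$ much larger. Cauchy estimates give
$$|\Delta(\rho^{C'})|\ge\rho^{C'M},\qquad|\Delta(s)|\le\rho^{-CM}\quad(|s|\le\rho^C).$$

In the disc $|s|<\rho^C$, the segment $[0,e^{-Q^2}]$ has harmonic measure at least a constant times $Q^{-2}$, seen from $\rho^{C'}$. The two-constants theorem therefore gives a real $s\in[0,e^{-Q^2}]$ with $|\Delta(s)|\ge e^{-Q^3}$.

At the corresponding point, $\|(D\Psi)^{-1}\|\le e^{2Q^3}$. So $\Psi$ has a holomorphic inverse on the polydisc of radius $e^{-Q^4}$ about a real point $(0,0,\chi^0)$. On its image, $|\eta|\le2e^{-Q^2}$. From now on we use $(a,z,\chi)$ in this polydisc as parameters.

**Step 4. Estimates in a strip.** For these values of $p$ and $\eta$, setting $h=0$ would give $\|\phi\|_r\le\omega^9$, and hence $z=O(e^{-rQ})$. The map $h\mapsto z$ is uniformly bi-Lipschitz. Therefore the actual $h$ is $O(e^{-rQ})$.

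Put $r'=r-\rho$. All frequencies of $U$ are at most $(1+\rho^2)Q$ in size, so $\|U\|_{r'}\le e^{-\rho Q/2}$. Step 2 now applies with $s=r'$. It gives
$$\|Y\|_{r'}\lesssim\omega^8,\qquad\|g-g^0\|_{r-2\rho}\le e^{-\rho K},\qquad\zeta=z_m+O\big(\omega^8e^{-r'q_m}|\xi|\big).\tag{16}$$
The last bound is the Cauchy estimate for $\zeta=O(\omega^9e^{-r'q_m})$.

**Step 5. Splitting.** Let $\varepsilon=e^{-Q^5}$. For each $m$ introduce a vector $b=(b_{-1},b_1,b_2,b_4)$ and the function
$$P_b(x)=\frac{b_{-1}}x+b_1x+b_2x^2-x^3+b_4x^4.$$
The four equations $P_b'(\beta\pm1)=P_b''(\beta\pm1)=0$ are linear in $b$. At $\beta=0$ the system is nonsingular, with solution $(3,6,0,0)$. For this solution,
$$P_b'(x)=-3(x-1/x)^2,\qquad P_b'''(\pm1)=-24.$$

For small $\beta$, the solution satisfies
$$x^2P_b'(x)=\big((x-\beta)^2-1\big)^2\big(4b_4x+16\beta b_4-3\big).$$
The coefficient of $x$ must vanish, so $b_4=3\beta/(1+15\beta^2)$. Choose a real $\beta_m=O(\varepsilon\rho^{-4})$ for which $b_4=\varepsilon\chi_m^0$. Call the corresponding solution $b^0$.

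For $|b-b^0|<\varepsilon^{3/2}$, prescribe simultaneously for all $m$
$$a_m=(\varepsilon^2b_1,\varepsilon b_2),\qquad\chi_m=\frac{b_4}\varepsilon,\qquad z_m=(s_m,0),\qquad\frac{e_1\mu_m}{2\lambda}=\varepsilon^4b_{-1}.$$
The last equation determines $s_m$. Indeed, by (14), its left side is $s_m^2u_m$ with $u_m$ holomorphic and $\lambda u_m=1+O(\omega)$. The system $s_m=\varepsilon^2\sqrt{b_{-1}/u_m}$ is then a contraction. All these parameters lie well inside the polydisc of Step 3.

For $\frac12<|x|<2$, define the new quasimomentum $k'$ and the corresponding value of $y$ by
$$k'=\hat k_m+\varepsilon x,\qquad y=\varepsilon x\sqrt{1+\mu_m/(\varepsilon x)^2}.$$
Then $\det X=(\varepsilon x)^2$. Substitution in (15) gives
$$\mathcal E_m=e_0+e_2\mu_m+2\varepsilon x+\lambda\varepsilon^3\big(P_b(x)+O(\varepsilon^{7/4})\big).\tag{17}$$
The error is holomorphic in $x$ and in all the vectors $b$.

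Take the new centres to be $\hat k_m+\varepsilon(\beta_m\pm1)$, and the new radius to be $\varepsilon^4$. Let the new energy functions be (17), as functions of $k'$ near these centres.

For any new parameter, the conditions (12) take the form $b=b^0+O(\varepsilon^{7/4})$, with a holomorphic right side. By Cauchy estimates on the polydisc of radius $\varepsilon^{3/2}$, this is a contraction. It determines all the vectors $b$ holomorphically. By (17), the new cubic coefficients are $4\lambda(1+O(\varepsilon^{1/2}))$.

It remains to verify (11). Put $\kappa=\varepsilon x$. By (14) and (16), $\xi/\kappa=1+O(\omega^8)$ and $|\zeta/\kappa|\lesssim\omega^8e^{-r'q_m}$. Since $X^2=-\kappa^2I$, the matrix
$$T_0=\frac{I+X\sigma_3/(i\kappa)}{\sqrt{2+2\xi/\kappa}}$$
has determinant one and satisfies $T_0^{-1}XT_0=i\kappa\sigma_3$. It lies in $SU(1,1)$ for real arguments.

The periodic function $T(\theta)=D(q_m\theta/2)\,T_0\,D(-q_m\theta/2)$ satisfies $\|T-I\|_{r'}\lesssim\omega^8$. Since $q_m\alpha\equiv2\hat k_m$,
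$$T(\theta+\alpha)^{-1}D(k)e^{g^0(\theta)}T(\theta)=D(k').$$

Take $V_p+U$ as the new potential and $B_me^YT$ as the new conjugacy, and keep $c(p)$. By (16), the new error in (11) is $O(e^{-\rho Q^6})$, which is less than $\varepsilon^{4A}$.

The increase in the defect and the distance from $V_{\hat p}$ are both $O(\omega)$. Since $\omega\ll\rho^{50}$, the proof is complete. ∎

## 6. Proof of Theorem 2

We must show that the contributions of the inflection points add, and that the rest of the spectrum does not cancel them. Both follow from positivity, using a weight supported on a Bohr set.

**Lemma 9.** *Let $\nu$ be a probability measure on $\mathbb T$, and let $T_1\ge1$. Suppose $|\hat\nu(N)|\le\Gamma(1+|N|)^{-1/3}$ for $|N|\le T_1$. For any $\varphi_1,\dots,\varphi_M\in\mathbb T$, there is $T\in[160^{-M}T_1,T_1]$ such that*
$$\nu\Big(\bigcup_m\big\{|\varphi-\varphi_m|_{\mathbb T}\le\tfrac1{10T}\big\}\Big)\le C\,\Gamma\,T^{-1/3},$$
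*where $C$ is an absolute constant.*

*Proof.* Put
$$R_T(N)=(1-|N|/T)_+\prod_m(1-|N\varphi_m|_{\mathbb T})_+,\qquad S_T=\sum_NR_T(N).$$
Each factor is positive definite, and $(1-|\cdot|_{\mathbb T})_+$ has mean $1/2\pi$. Hence $(2\pi)^{-M}T\le S_T\le2T$ for $T\ge1$. Choose $T\in[1,T_1]$ maximizing $S_T/\sqrt T$. Then $T\ge160^{-M}T_1$.

The polynomial $P(\varphi)=\sum_NR_T(N)e^{iN\varphi}$ is nonnegative. On each of the arcs in the statement, it is at least $S_T\cos(1.1)$.

Maximality gives $\sum_{|N|\le u}R_T(N)\lesssim S_T\sqrt{u/T}$ for $1\le u\le T$. Summing dyadically,
$$\int P\,d\nu\le\Gamma\sum_NR_T(N)(1+|N|)^{-1/3}\lesssim\Gamma S_TT^{-1/3}.$$
Dividing by $S_T$ proves the lemma. ∎

**The potential.** Start from Lemma 7 with width $r_0+1$ and very small radius and defect. Apply Proposition 8 repeatedly. The radii satisfy $\rho_{n+1}=\exp(-4\rho_n^{-C_1})$. The widths stay above $r_0$, and the defects stay below $\min(\epsilon_0/2,10^{-3})$.

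Let $V_n$ be the potential $V_{\hat p}$ selected in generation $n$. These converge to a real $V$ with
$$\|V\|_{r_0}<\epsilon_0,\qquad\|V-V_n\|_{r_0}\le2\rho_n^{50}.$$

**A positive measure.** Let $\widehat H_k$ be the operator (13) for this $V$. Let $\nu_k$ be its spectral probability measure for the constant function $1$. The operator $H_\theta$ acts on sequences $e^{ikn}u(\theta+n\alpha)$ as $\widehat H_k$ acts on $u$. Fourier inversion therefore gives
$$\int\langle\delta_0,e^{-itH_\theta}\delta_{-N}\rangle\frac{d\theta}{2\pi}=\iint e^{i(Nk-tE)}\,d\nu_k(E)\,\frac{dk}{2\pi}.\tag{18}$$

Fix a large $n$, and write $\rho=\rho_n$ and $c=c(\hat p)$. Let $\nu$ be the image on $\mathbb T$ of $d\nu_k(E)\,dk/2\pi$ under $\varphi=E/(2c)-k$. Take $t=N/(2c)$ in (18). Then $\nu$ satisfies the hypothesis of Lemma 9 with $T_1=\rho^{-20}$ and
$$\Gamma\lesssim\sup_{0\le t\le T_1}(1+t)^{1/3}\mathcal D(t).$$

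**Its mass near the inflection points.** Let $k$ be real with $|k-\hat k_m|<\rho$, and let $u$ be the $(1,1)$ entry of $B_m(k,\hat p)$. By (11),
$$\|(\widehat H_k-c\,\mathcal E_m(k,\hat p))u\|\lesssim\rho^{50}.$$
Also, $u$ is uniformly within $10^{-3}$ of the constant $-i$. By the spectral theorem,
$$\nu_k\{|E-c\,\mathcal E_m(k,\hat p)|\le\rho^{40}\}\ge\tfrac12.\tag{19}$$

Put $\varphi_m=\frac12\mathcal E_m(\hat k_m,\hat p)-\hat k_m$, and let $T$ be given by Lemma 9. Since $M^2\le\log(1/\rho)$, we have $\rho^{-19}\le T\le\rho^{-20}$. By (12),
$$\big|\tfrac12\mathcal E_m(k,\hat p)-k-\varphi_m\big|\lesssim4^n|k-\hat k_m|^3+\rho^{-4}|k-\hat k_m|^4.$$
For a small constant $c_0$, the left side is at most $1/(20T)$ whenever $|k-\hat k_m|\le c_0(4^nT)^{-1/3}$. These $2^n$ intervals of $k$ are disjoint modulo $2\pi$. With (19), we obtain
$$\nu\Big(\bigcup_m\big\{|\varphi-\varphi_m|_{\mathbb T}\le\tfrac1{10T}\big\}\Big)\gtrsim2^n(4^nT)^{-1/3}=2^{n/3}T^{-1/3}.$$

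**Conclusion.** Lemma 9 now gives times $t_n\le\rho_n^{-20}$ with
$$(1+t_n)^{1/3}\mathcal D(t_n)\gtrsim2^{n/3}.$$
Since $\mathcal D\le1$, we have $t_n\to\infty$. The numbers $y_n=\rho_n^{-2C_1}$ satisfy $t_n\le y_n$ and $\log y_{n+1}\le y_n$. Hence $\log^*t_n\le n+O(1)$, which proves Theorem 2. ∎

## References

[A] A. Avila, *KAM, Lyapunov exponents and the spectral dichotomy for typical one-frequency Schrödinger operators*, arXiv:2307.11071.

[AJ] A. Avila, S. Jitomirskaya, *Hölder continuity of absolutely continuous spectral measures for one-frequency Schrödinger operators*, Comm. Math. Phys. 301 (2011).

[BDFY] A. Black, D. Damanik, J. Fillman, G. Young, *Dispersive estimates for limit-periodic Schrödinger operators*, arXiv:2611.31497.

[BZ] D. Bambusi, Z. Zhao, *Dispersive estimate for quasi-periodic Schrödinger operators on 1-d lattices*, Adv. Math. 366 (2020), 107071.

[DF] D. Damanik, J. Fillman, *One-Dimensional Ergodic Schrödinger Operators*, I and II, AMS, 2022 and 2024.

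[DFY] D. Damanik, J. Fillman, G. Young, *Optimal dispersion for discrete periodic Schrödinger operators*, arXiv:2505.14475.

[E] L. H. Eliasson, *Floquet solutions for the 1-dimensional quasi-periodic Schrödinger equation*, Comm. Math. Phys. 146 (1992).

[HA] S. Hadj Amor, *Hölder continuity of the rotation number for quasi-periodic co-cycles in SL(2,ℝ)*, Comm. Math. Phys. 287 (2009).

[HY] X. Hou, J. You, *Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems*, Invent. Math. 190 (2012).

[LYZZ] M. Leguil, J. You, Z. Zhao, Q. Zhou, *Asymptotics of spectral gaps of quasi-periodic Schrödinger operators*, arXiv:1712.04700.

[Si] B. Simon, *Szegő's Theorem and Its Descendants*, Princeton University Press, 2011.

[SKW] A. Sagiv, R. Kassem, M. I. Weinstein, *Dispersive decay estimates for periodic Jacobi operators on the half-line*, arXiv:2505.14498.

[T] G. Teschl, *Jacobi Operators and Completely Integrable Nonlinear Lattices*, AMS, 2000.

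[WZ] Z. Wang, Q. Zhou, *Square-root profiles and sharp Fourier decay of quasiperiodic spectral measures*, arXiv:2610.18259.
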